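\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\freq}{freq}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Stationary cascades and arbitrary tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximum of $X_n(x)=\sum_{k<n}Y_k(2^kx)$, where the $Y_k$ are independent copies of a stationary random field on $\R^d$ with a finite range of dependence. This is the translation invariant counterpart of a branching random walk. It has no branching property and need not be close to Gaussian. We establish a dichotomy which requires no regularity of the tails. If the field has no exponential moment, then no centring makes the maximum tight, and after one non-linear change of scale the maxima over disjoint cubes become independent Gumbel variables. If it has an exponential moment then, under non-degeneracy and continuity conditions, the maximum centred at its median converges to a randomly shifted Gumbel law. The second result includes the infinite variance case and first order phase transitions.
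\end{abstract}

\maketitle

\section{Introduction}

Build a random landscape over $\R^d$ one scale at a time. Start with a stationary random field $Y$ whose restrictions to sets more than a fixed distance apart are independent. Add an independent copy compressed by a factor $2$, then one compressed by a factor $4$, and so on. After $n$ steps the height at $x$ is
\[
X_n(x)=\sum_{k=0}^{n-1}Y_k(2^kx).
\]
We call $\{X_n\}_{n\ge0}$ the stationary cascade generated by $Y$. Our subject is its maximum $M_n$ over the unit cube.\medskip

The exponentials of such fields are basic models of multifractals~\cite{Kahane,MNR}. They include products of pulses~\cite{BM}, log-infinitely divisible cascades~\cite{BacryMuzy} and star scale invariant fields~\cite{RSV}. If $Y$ is replaced by a field taking independent constant values on the unit cubes of the lattice, then $X_n$ is a branching random walk (BRW) on the $2^d$-ary tree. A stationary cascade has no such tree, since neighbouring cubes are dependent at every scale. Still, the results for BRW indicate what to expect, so we recall them first.\medskip

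Suppose that the displacements of a BRW have exponential moments. In the so-called boundary case, under a finite variance condition and conditions of $L\log L$ type, A\"id\'ekon~\cite{Aidekon} proved that the centred maximum has a limit with distribution function
\begin{equation}\label{eq:gumbel}
x\mapsto\EE\big[\exp\{-Ze^{-\theta x}\}\big],
\end{equation}
where $Z$ is a multiple of the limit of the derivative martingale. If the Laplace transform of the displacements becomes infinite too early, the walk cannot be reduced to the boundary case. This is known as a first order phase transition. Here a limit of the form~\eqref{eq:gumbel} was obtained by Barral, Hu and Madaule~\cite{BHM} for exponential tails with a regularly varying correction, and by Chen and Hou~\cite{ChenHou} for a stretched exponential correction.\medskip

Without exponential moments the known results again go class by class. Regularly varying tails were treated in~\cite{Durrett} and stretched exponential tails in~\cite{Gantert,DG}. Bhattacharya, Dyszewski, Gantert and Palmowski~\cite{BDGP} considered tails $e^{-L(t)}$ with $L$ slowly varying. When $L(t)=o(\log t)$ no affine normalisation is possible, and they obtained a limit law by applying the non-linear map $L$ to the maximum.\medskip

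For stationary cascades much less is known. Madaule~\cite{Madaule} proved convergence to~\eqref{eq:gumbel} for star scale invariant Gaussian fields, and Ding, Roy and Zeitouni~\cite{DRZ} treated a wide class of log-correlated Gaussian fields. Both proofs use Gaussian decompositions or comparisons. For other generators, the work we are aware of concerns the associated random measures, see for example~\cite{RSV,Junnila}, rather than the law of the maximum.\medskip

We show that neither a tree nor a particular form of the tail is needed, and that only two regimes have to be distinguished. Whenever $Y(0)$ has no exponential moment, the phenomenon found in~\cite{BDGP} occurs: for a single non-decreasing function $L$,
\[
L(M_n)-nd\log2
\]
converges to the Gumbel law. When $Y(0)$ has an exponential moment, then under non-degeneracy and continuity conditions $M_n$ minus its median converges to a law of the form~\eqref{eq:gumbel}. One argument covers the boundary case, with finite or infinite variance, and first order transitions.\medskip

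Section~\ref{sec:main} contains the assumptions and the two main statements, Theorems~\ref{thm:heavy} and~\ref{thm:light}. In Section~\ref{sec:path} we study the steps taken by the highest point, and in Section~\ref{sec:proofs} we prove the theorems. Distances refer to the supremum norm. Cubes are closed, with sides parallel to the axes, and $|A|$ is the volume of $A$. We write $U=[0,1]^d$ and $B_\rho=[-\rho,\rho]^d$. A dyadic cube of level $i$ has side $2^{-i}$, and $\osc_Af=\sup_Af-\inf_Af$. The letter $C$ stands for constants that may differ between occurrences.

\section{Main results}\label{sec:main}

We regard $Y$ as a random element of the standard Borel space of upper semicontinuous functions $\R^d\to\R$, with the $\sigma$-field generated by the maxima over compact sets.

\begin{assumption}\label{as:field}
The field $Y$ is stationary, and its paths are upper semicontinuous and locally bounded. It has range of dependence $R\in[1,\infty)$, that is, its restrictions to any two sets at distance more than $R$ are independent.
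\end{assumption}

Put $M_n(A)=\max_AX_n$, so that $M_n=M_n(U)$, and let $m_n$ be a median of $M_n$. Let $\F_k=\sigma(Y_0,\dots,Y_{k-1})$. The field $X_n-X_k$ is independent of $\F_k$, is distributed as $X_{n-k}(2^k\,\cdot)$ and has range of dependence $R2^{-k}$. These facts will be used without comment.

\begin{assumption}\label{as:heavy}
For every $\lambda>0$ one has $\EE[e^{\lambda Y(0)}]=\infty$.
\end{assumption}

Nothing else is required of either tail. In particular, the law of $Y(0)$ may be lattice or lacunary, and it need not be subexponential.

\begin{thm}[The heavy tailed case]\label{thm:heavy}
Under Assumptions~\ref{as:field} and~\ref{as:heavy},
\[
\sup_{s\in\R}\PP[s\le M_n\le s+1]\to0 .
\]
Moreover, there is a non-decreasing function $L\colon\R\to\R$ such that, for all cubes $A_1,\dots,A_p$ with disjoint interiors and all $x_1,\dots,x_p\in\R$,
\[
\PP\big[L(M_n(A_i))-nd\log2\le x_i,\ i\le p\big]\to\exp\Big\{-\sum_{i\le p}|A_i|e^{-x_i}\Big\}.
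\]
\end{thm}

The proof makes no use of the principle of one big jump. We show that the steps taken by the highest point are, in frequency, no larger than typical steps. The reason is that enough competitors to produce an atypical run of steps are also enough to produce a far more profitable large jump. Resampling one generation then shows that the tail of $M_n$ is almost superharmonic for a symmetric random walk, hence almost constant on bounded intervals.\medskip

For the second regime put
\[
\psi(\lambda)=d\log2+\log\EE[e^{\lambda Y(0)}],\qquad v=\inf_{\lambda>0}\psi(\lambda)/\lambda .
\]
Assumption~\ref{as:heavy} fails exactly when $v<\infty$. Write $Y^*=\max_{B_1}Y$ and $\omega(\rho)=\sup_{B_\rho}|Y-Y(0)|$.

\begin{assumption}\label{as:light}
The speed $v$ is finite and equals $\psi(\theta)/\theta$ for some $\theta>0$. The law of $Y(0)$ is not concentrated on any set $a+h\mathbb{Z}$. For some $\alpha>0$ and all $\rho\le1$,
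\begin{equation}\label{eq:cont}
\EE\big[e^{\theta Y^*}\big]<\infty,\qquad\EE\big[e^{\theta Y^*}\min\{1,\omega(\rho)\}\big]\le C\rho^\alpha .
\end{equation}
\end{assumption}

A finite infimum is automatically attained when $Y(0)$ is unbounded above. Condition~\eqref{eq:cont} limits the influence of thin spikes, which the law of $Y(0)$ cannot detect, but it allows discontinuities. No moment beyond the order $\theta$ is assumed. Thus $\EE[Y(0)^2e^{\theta Y(0)}]$ may be infinite, and $\EE[(Y(0)-v)e^{\theta Y(0)}]$ may be strictly negative, which is the case of a first order transition.

For a function $g\ge0$ write $Z(g)=\int g\,\ud Z$ and
\[
T_kg(y)=g(2^{-k}y)\exp\{\theta(X_k(2^{-k}y)-kv)\}.
\]

\begin{df}
A locally finite random measure $Z$ on $\R^d$ is called \emph{invariant} if it is stationary, has range of dependence $R$, is not a.s.\ zero, and its Laplace functional $\Phi(g)=\EE[e^{-Z(g)}]$ satisfies $\Phi(g)=\EE[\Phi(T_1g)]$ for all measurable $g\ge0$.
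\end{df}

The last condition is Mandelbrot's star equation: $Z(\ud x)$ has the law of $e^{\theta(Y(x)-v)}Z(2\,\ud x)$, with $Y$ independent of $Z$. Let $\mathcal{C}$ be the class of compactly supported, upper semicontinuous functions $g\colon\R^d\to[0,\infty)$ which are continuous almost everywhere.

\begin{thm}[The light tailed case]\label{thm:light}
Under Assumptions~\ref{as:field} and~\ref{as:light}, $m_{n+1}-m_n\to v$. There is an invariant measure $Z$, unique in law, with $\EE[e^{-Z(U)}]=1/2$. It charges every cube a.s. It can be realised as a measurable function of $\{Y_k\}_{k\ge0}$ so that, for all $g\in\mathcal{C}$ and $k\ge0$,
\[
\PP\big[g\,e^{\theta(X_n-m_n)}\le1\text{ on }\R^d\,\big|\,\F_k\big]\to\EE\big[e^{-Z(g)}\,\big|\,\F_k\big]\quad\text{a.s.}
\]
\end{thm}

In other words, the peaks of $X_n-m_n$ form in the limit a Cox process with intensity $Z(\ud x)\,\theta e^{-\theta y}\ud y$. Taking $g=e^{-\theta x}\ind_U$ gives
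\[
\PP[M_n\le m_n+x]\to\EE\big[\exp\{-Z(U)e^{-\theta x}\}\big].
\]
The conditional statement is the analogue of the Lalley--Sellke theorem~\cite{LS}. For the best known non-Gaussian example the two theorems cover all tails.

\begin{cor}\label{cor:pulses}
Let $(x_i,\rho_i,\xi_i)$ be a Poisson process on $\R^d\times[1/2,1]\times\R$ with intensity $\ud x\,\rho^{-d-1}\ud\rho\,\nu(\ud\xi)$. Suppose that $\nu$ is finite, charges $(0,\infty)$ and is not concentrated on any $h\mathbb{Z}$. Let $Y$ be the upper semicontinuous version of $\sum_i\xi_i\ind_{x_i+B_{\rho_i}}$. If $\int e^{\lambda\xi}\nu(\ud\xi)<\infty$ for some $\lambda>0$, then Theorem~\ref{thm:light} applies. Otherwise Theorem~\ref{thm:heavy} applies.
\end{cor}

\begin{proof}
Only~\eqref{eq:cont} needs checking. We have $\int e^{\theta\xi}\nu(\ud\xi)<\infty$, and $Y^*$ is at most the sum of $\xi_i^+$ over the pulses meeting $B_1$. Further, $\omega(\rho)=0$ unless the boundary of a pulse meets $B_\rho$, and such pulses have total intensity $O(\rho)$. The Mecke formula gives~\eqref{eq:cont} with $\alpha=1$.
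\end{proof}

The proof of Theorem~\ref{thm:light} uses no ballot estimates and no second moments. Since the first moment bound is sharp up to a factor $e^{o(n)}$, the highest point takes typical tilted steps in most generations. At such a generation one may insert a step, or shift the height, at a known cost. This is a non-linear version of the argument behind strong ratio limit theorems~\cite{KO}. Tightness then follows from a doubling argument in the spirit of Dekking and Host~\cite{DH}, and every limit point is directed by an invariant measure. To prove that this measure is unique we adapt the slow variation and first passage method developed for the smoothing transform~\cite{BK,ABM}. Stopping lines are not available here, and we use a Palm measure in their place.

The generality has a price. We give no closed formula for $L$, no expansion of $m_n$ beyond the first order, and no description of the clusters around the peaks. In the special cases cited in the introduction the normalisation is explicit.

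\section{Estimates along the maximiser}\label{sec:path}

In this section $A$ is a fixed cube and $x^*=x_n^*$ is the lexicographically first point of $A$ at which $X_n$ attains $M_n(A)$.

\subsection{The heavy tailed case}

Let $\xi_k=Y_k(2^kx^*)$ and $\pi_n=n^{-1}\sum_{k<n}\delta_{\xi_k}$.

\begin{lem}\label{lem:steps}
Under Assumptions~\ref{as:field} and~\ref{as:heavy}, for all $y\in\R$ and $\delta\in(0,1)$,
\[
\PP\big[\pi_n((y,\infty))>\PP[Y(0)\ge y]+5\delta\big]\to0 .
\]
\end{lem}

\begin{proof}
Put $p=\PP[Y(0)\ge y]$. Suppose that the probability exceeds some $\eta>0$ along a subsequence. We work along it and may assume that $\EE[\pi_n]$ converges weakly to a law $\pi$ on $[-\infty,\infty]$.\medskip

\emph{Step 1: large steps are rare.} The function $H(s)=-\log\PP[Y(0)\ge s]$ is finite, non-decreasing and left continuous on $\R$, and $\EE[e^{H(Y(0))/2}]\le2$. Let $\varphi$ be bounded, continuous and non-decreasing, with $0\le\varphi\le H/2$. By upper semicontinuity, $\EE[\exp\varphi(\max_{B_{2^{-i}}}Y)]\le3$ for some $i$. Covering $A$ by $C2^{dn}$ balls of radius $2^{-n}$ gives
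\[
\EE\Big[\exp\sum_{k<n-i}\varphi(\xi_k)\Big]\le C(3\cdot2^d)^n .
\]
By Jensen's inequality $\int\varphi\,\ud\pi\le\log(3\cdot2^d)$. Monotone convergence yields $\int H\,\ud\pi<\infty$, where $H(\infty)=\infty$.

Fix $s_0>0$ with $H(s_0)>0$. Assumption~\ref{as:heavy} gives $\liminf_{s\to\infty}H(s)/s=0$. So we can let $s\to\infty$ through values for which $H(s)/s\to0$ and
\[
H(s)/s\le H(u)/u\qquad\text{for }s_0\le u\le s .
\]
Put $K=\lceil2H(s)/\delta^2\rceil$. Then $K\to\infty$ and $K=o(s)$. Sample $k_1,\dots,k_K$ uniformly from $\{0,\dots,n-1\}$, independently of each other and of the fields. If $s_1\ge s_0$ and $Ks_1\le s/4$, a union bound and Markov's inequality give
\begin{align*}
\limsup_n\PP\Big[\sum_i\xi_{k_i}^+\ge\frac s2\Big]
&\le K\pi([s,\infty])+\frac{4K}s\int_{[s_1,s]}u\,\pi(\ud u)\\
&\le\frac{5K}{H(s)}\int_{[s_1,\infty]}H\,\ud\pi .
\end{align*}
As $s_1$ is arbitrary, the left side tends to $0$ when $s\to\infty$.\medskip

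\emph{Step 2: removing the left tail.} Choose $r\ge1$ so that $\PP[\max_{2^{-r}U}Y>y]\le p+\delta$. For $b>0$ put $Y_k^\flat=\min\{Y_k+b,0\}$. Call a dyadic cube $Q$ of level $k+r$ \emph{high} if $\max_QY_k(2^k\,\cdot)>y$, and \emph{suspect} if $\PP[Q\text{ is high}\mid Y_k^\flat]>p+2\delta$.

With probability $1-\eps_b$, where $\eps_b\to0$ as $b\to\infty$, the field $Y_k^\flat$ vanishes within distance $R+1$ of $2^kQ$. Its restriction to the remaining points is independent of the event that $Q$ is high. Hence this event has covariance at most $2\eps_b$ with any event in $\sigma(Y_k^\flat)$, and $\PP[Q\text{ is suspect}]\le2\eps_b/\delta$. Fix $b$ so that $2^{d+1}(2\eps_b/\delta)^\delta<1$. By a union bound, with probability tending to one no cube of level $n+r-1$ meeting $A$ is contained in more than $\delta n$ suspect cubes.

Fix a nested sequence of dyadic cubes containing $x^*$. Call the generation $k$ \emph{marked} if the cube of level $k+r$ in this sequence is high and not suspect. With probability at least $\eta-o(1)$, at least $(p+4\delta)n$ generations are marked. Therefore, if $s$ and then $n$ are large, the following event $E$ has probability at least $\eta/2$: the $k_i$ are at mutual distances at least $r$, we have $\sum_i\xi_{k_i}^+<s/2$, and at least $(p+3\delta)K$ of the $k_i$ other than the largest are marked. We may also assume $bK\le s/2$.\medskip

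\emph{Step 3: the event $E$ is unlikely.} Condition on a sample with gaps at least $r$, and let $k$ be its largest element. Put
\[
f(x)=\sum_{l<n,\ l\notin\{k_1,\dots,k_K\}}Y_l(2^lx)+\sum_{k_i\ne k}Y_{k_i}^\flat(2^{k_i}x),
\]
and let $\mathcal{G}$ be generated by the fields in these two sums. Then
\begin{equation}\label{eq:base}
X_n\ge f+Y_k(2^k\,\cdot)-bK,\qquad X_n(x^*)\le f(x^*)+\sum_i\xi_{k_i}^+ .
\end{equation}
Rank the cubes $Q$ of level $k$ which meet $A$ by $\max_{Q\cap A}f$. Let $N=\lceil e^{\delta^2K}\rceil$, and call the first $\lceil R+3\rceil^dN$ of them \emph{leading} (all of them, if there are fewer).

Suppose that not all cubes are leading, and let $h$ be the lowest value of a leading cube. Some $N$ leading cubes are at mutual distances more than $R2^{-k}$. Pick a maximiser of $f$ on $Q\cap A$ in each. Given $\mathcal{G}$, the values of $Y_k(2^k\,\cdot)$ at these points are independent copies of $Y(0)$. Outside an event of probability $(1-e^{-H(s)})^N\le\exp\{-e^{H(s)}\}$ one of them is at least $s$, so that $M_n(A)\ge h+s/2$ by~\eqref{eq:base}. On $E$ this forces $f(x^*)>h$. Thus, up to this exceptional event, on $E$ the cube of level $k$ containing $x^*$ is leading.

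The leading cubes are $\mathcal{G}$-measurable. Given $\mathcal{G}$, the ancestors of a leading cube at the levels $k_i+r$, $k_i\ne k$, are high independently. Each has conditional probability at most $p+2\delta$ of being high, unless it is suspect. Hoeffding's inequality now gives
\[
\PP[E]\le\exp\{-e^{H(s)}\}+CNe^{-2\delta^2K}.
\]
The right side tends to $0$ as $s\to\infty$, a contradiction.
\end{proof}

\subsection{The light tailed case}

Let Assumptions~\ref{as:field} and~\ref{as:light} hold. Replacing $Y$ by $\theta(Y-v)$, we assume in all that concerns this case that
\[
\theta=1,\qquad v=0,\qquad 2^d\,\EE[e^{Y(0)}]=1 .
\]
Under $\hP$ let the $Y_k$ be independent, each with density $2^de^{Y_k(0)}$ with respect to its original law. Put $S_k=X_k(0)$. For $0<\lambda\le1$ we have $\hE[e^{-\lambda S_1}]=e^{\psi(1-\lambda)}\in[1,\infty)$. Hence $\hE[S_1]\le0$ and
\begin{equation}\label{eq:liminf}
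\liminf_{k\to\infty}S_k=-\infty\qquad\hP\text{-a.s.}
\end{equation}
Let $D(Y)$ be the least integer $a\ge0$ such that $\omega(2^{-i})\le2^{-\alpha i/2}$ for all $i\ge a$. By~\eqref{eq:cont} and Markov's inequality,
\begin{equation}\label{eq:D}
\EE\big[e^{Y^*};\,D(Y)>a\big]\le C2^{-\alpha a/2}.
\end{equation}
In particular $Y$ is a.s.\ continuous at $0$, and so a.s.\ continuous almost everywhere. Summing over the generations, for any integer $r\ge0$,
\begin{equation}\label{eq:osc}
\osc_{B_{2^{-j-r}}}X_j\le C2^{-\alpha r/2}\quad\text{if }D(Y_k)\le j-k+r\text{ for all }k<j .
\end{equation}

The next lemma follows the classical embedding argument for the speed of a BRW~\cite{Biggins}.

\begin{lem}\label{lem:lln}
For every $\eps>0$, $\PP[M_n(A)>-3\eps n]\to1$.
\end{lem}

\begin{proof}
Since $\psi\ge0$ and $\psi(0+)=d\log2$, we have $\inf_{\lambda\ge0}(\psi(\lambda)+\lambda\eps)>0$. By Cram\'er's theorem and continuity at $0$, there are $K$ and $r$ such that
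\[
\mu=2^{dK}\,\PP[X_K\ge-2\eps K\text{ on }B_{2^{-K-r}}]>1 .
\]
Then $X_{NK}\ge-2\eps NK$ on a given ball of radius $2^{-NK-r}$ with probability at least $\mu^N2^{-dNK}$. For large $N$ the ball $B_{2^{-r}}$ contains $2^{dNK}/C$ such balls at mutual distances more than $R2^{-NK}$. Regard those on which the inequality holds as its children, and iterate. This is a Galton--Watson process, which is supercritical if $N$ is large. Now take a large $k$, bounded in $n$, such that $NK$ divides $n-k$. Start independent copies of the process at generation $k$ from many separated balls in $A$. With probability close to one some copy survives, and $X_k$ is bounded on $A$.
\end{proof}

From now on $A$ is dyadic, of non-negative level. Let $z$ be the centre of a dyadic cube of level $n$ in $A$ which contains $x^*$, and put $Y_k^z=Y_k(2^kz+\cdot)$. The \emph{frequency} of a family of events $E_{n,j}$ is
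\[
\freq(E_{n,j})=\limsup_{n\to\infty}\frac1n\sum_{j<n}\PP[E_{n,j}].
\]
It is unaffected by shifting $j$ by a constant or by omitting boundedly many~$j$.

\begin{lem}\label{lem:typical}
Fix integers $K,i\ge1$ and $\eps>0$.
\begin{enumerate}
\item[(a)] For measurable sets $\mathcal{A}_{n,j}$ of $K$-tuples of paths,
\[
\freq\big((Y_j^z,\dots,Y_{j+K-1}^z)\in\mathcal{A}_{n,j}\big)\le\sup_{n,j}\hP[(Y_0,\dots,Y_{K-1})\in\mathcal{A}_{n,j}].
\]
\item[(b)] The point $z$ is within $2^{-j-i}$ of the boundary of its dyadic cube of level $j$ with frequency at most $2d\,2^{-i}$.
\item[(c)] $\freq(\osc_{z+B_{2^{-j-r}}}X_j>\eps)\to0$ as $r\to\infty$.
\item[(d)] $\PP[\operatorname{dist}(z,\partial A)\le2^{-\eps n}]\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Define a reference law $\mathbb{Q}_n$ for $(z,Y_0^z,\dots,Y_{n-1}^z)$ as follows. The coordinates are independent, $z$ is uniform among the centres, and $Y_k^z$ has density proportional to $\exp\{\max_{B_{2^{k-n}}}Y\}$ with respect to the law of $Y$. By~\eqref{eq:cont},
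\[
0\le\EE\big[\exp\{\textstyle\max_{B_\rho}Y\}-e^{Y(0)}\big]\le C\rho^\alpha .
\]
So the product of the normalising constants is at most $C2^{-dn}$. The reference law of $Y_k^z$ is within $C2^{-\alpha(n-k)}$ of the $\hP$-law of $Y_k$ in total variation. By~\eqref{eq:D}, under $\mathbb{Q}_n$ the variables $D(Y_k^z)$ have uniformly exponential tails.

We have $M_n(A)\le\sum_k\max_{B_{2^{k-n}}}Y_k^z$. Summing over the possible centres and using Markov's inequality, we get for any event $E$ determined by $z$ and the $Y_k^z$, and any $\delta>0$,
\[
\PP[E,\ M_n(A)\ge-\delta n]\le Ce^{\delta n}\mathbb{Q}_n[E].
\]
By Lemma~\ref{lem:lln}, events whose $\mathbb{Q}_n$-probability decays exponentially therefore have $\PP$-probability tending to $0$. This gives (d).

Under $\mathbb{Q}_n$ the events in (a) are independent along each residue class modulo $K$. The events in (b) depend on $i$ consecutive binary digits of $z$, so they are independent along the residue classes modulo $i$. Both claims follow from Hoeffding's inequality. For (c), the condition in~\eqref{eq:osc} fails for at most $\sum_k(D(Y_k^z)-r)^+$ values of $j$. Given $\eta>0$, Chernoff's bound shows that for large $r$ this sum exceeds $\eta n$ with exponentially small $\mathbb{Q}_n$-probability.
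\end{proof}

The last estimate says that, seen from a typical generation, the remaining gain of the maximiser is exceptionally large.

\begin{lem}\label{lem:rare}
Let $Q$ be a cube and $\eta>0$. If $\PP[M_k(Q)\ge q_k]\ge\eta$ for all $k$, then
\[
\freq\big(X_n(x^*)-X_j(x^*)\le q_{n-j}\big)=0 .
\]
\end{lem}

\begin{proof}
Put $\Delta_j=M_n(A)-X_j(z)-q_{n-j}$. By Lemma~\ref{lem:typical}(c) it is enough to show that $\freq(\Delta_j\le1)=0$.

Given $N$, choose $\rho$ so that $B_\rho$ contains $N$ translates of $Q$ at mutual distances more than $R$. Consider the balls of radius $\rho2^{-j}$ in $A$ whose centres are centres of cubes of level $n$. Let $h_j$ be the largest infimum of $X_j$ over such a ball. Conditioning on $\F_j$ gives
\[
\PP[M_n(A)<h_j+q_{n-j}]\le(1-\eta)^N .
\]
By part (d), the ball around $z$ is one of these balls outside an event of frequency $0$. The oscillation of $X_j$ on it exceeds $b$ with a frequency which tends to $0$ as $b\to\infty$. To see this, apply (c) to $X_{j-k}$ for a large fixed $k$, and (a) to the last $k$ generations. Hence $\freq(\Delta_j<-b)\to0$ as $b\to\infty$.

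Now fix $b\ge1$ and call $j$ \emph{close} if $|\Delta_j|\le b$. If $j$ and $j+iK$ are both close, then $X_{j+iK}(z)-X_j(z)$ lies in a deterministic interval of length $4b$. By (a), for each $i\ge1$ this has frequency at most $\eps_K=\sup_y\hP[|S_K-y|\le2b]$. At most $n/N+K$ close indices $j$ have no close index among $j+K,\dots,j+NK$. So close indices have frequency at most $1/N+N\eps_K$. Since $\eps_K\to0$ for a non-degenerate random walk, this frequency is $0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

Both theorems use the following observation.

\begin{lem}\label{lem:super}
Let $S$ be a random walk with $\liminf S_k=-\infty$ a.s. If $w\colon\R\to[0,\infty)$ is non-increasing and $\EE[w(s+S_1)]\le w(s)$ for all $s$, then $w$ is constant.
\end{lem}

\begin{proof}
Stop the supermartingale $w(s+S_k)$ when $S_k\le-b$. This gives $w(s)\ge w(s-b)$.
\end{proof}

\subsection{The heavy tailed case}

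Assumptions~\ref{as:field} and~\ref{as:heavy} hold in this subsection.

\begin{prop}\label{prop:flat}
For every cube $A$, $\sup_s\PP[s\le M_n(A)\le s+1]\to0$.
\end{prop}

\begin{proof}
Otherwise there are $s_n$ such that, along a subsequence, $M_n(A)-s_n$ converges in law on $[-\infty,\infty]$ to a variable $M$ with $\PP[M\in\R]>0$. Let $V$ be uniform on $(0,1)$ and independent of the fields. Let $k$ be the generation for which $\xi_k$ has rank $\lceil nV\rceil$ in increasing order, ties being broken by the index. Let $\xi$ be the $V$-quantile of the law of $Y(0)$. Each of $k$ and $\xi$ is independent of the fields. By Lemma~\ref{lem:steps}, $(\xi_k-\xi)^+\to0$ in probability.

Replace $Y_k$ by an independent copy $Y'$. The new maximum has the law of $M_n(A)$. It is at least $M_n(A)-\xi_k+\xi'$, where $\xi'=Y'(2^kx^*)$ is a copy of $Y(0)$ independent of $V$ and of the original fields. In the limit, $w(s)=\PP[M>s]$ satisfies $w(s)\ge\EE[w(s+\xi-\xi')]$. The variable $\xi-\xi'$ is symmetric and non-degenerate, so $w$ is constant by Lemma~\ref{lem:super}. This contradicts $\PP[M\in\R]>0$.
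\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
The first claim is Proposition~\ref{prop:flat}. If the cubes $A_i$ are disjoint, then for a large fixed $k$ the maxima of $X_n-X_k$ over them are independent. They differ from the $M_n(A_i)$ by tight amounts. So Proposition~\ref{prop:flat} gives, uniformly in the $s_i$,
\begin{equation}\label{eq:indep}
\PP[M_n(A_i)\le s_i,\ i\le p]-\prod_{i\le p}\PP[M_n(A_i)\le s_i]\to0 .
\end{equation}

Take any sequence $s_n$. Along a subsequence the limits $\lambda(\rho)=-\lim\log\PP[M_n(\rho U)\le s_n]\in[0,\infty]$ exist for all rational $\rho>0$. Put $\mu=\limsup_{\rho\to0}\rho^{-d}\lambda(\rho)$. Pack a cube $A$ with small disjoint cubes of equal side which fill almost all of its volume. By~\eqref{eq:indep}, $\limsup\PP[M_n(A)\le s_n]\le e^{-\mu|A|}$. If $\mu<\infty$, a covering by small cubes shows that $\limsup\PP[M_n(E)>s_n]\le\mu|E|$ for every finite union $E$ of boxes. Applying this to the part of $A$ left out by the packing, we obtain $\PP[M_n(A)\le s_n]\to e^{-\mu|A|}$ in all cases.

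Write $F_n(s)=\PP[M_n\le s]$. We have shown that $\PP[M_n(A)\le s]-F_n(s)^{|A|}\to0$ uniformly in $s$. Shrinking the cubes slightly and using~\eqref{eq:indep}, we get for cubes with disjoint interiors, uniformly in the $s_i$,
\begin{equation}\label{eq:poisson}
\PP[M_n(A_i)\le s_i,\ i\le p]-\prod_{i\le p}F_n(s_i)^{|A_i|}\to0 .
\end{equation}
Next, $M_{n+1}$ differs from a copy of $M_n(2U)$ by at most $\sup_U|Y_0|$. Hence $F_{n+1}-F_n^{2^d}\to0$ uniformly. Since $F_n(m_n)\to1/2$, it follows that $F_n(m_{n+k})\to2^{-2^{-dk}}$ for each $k\in\mathbb{Z}$, and that $m_{n+1}-m_n\to\infty$. The non-decreasing functions
\[
L_n(s)=nd\log2-\log(-\log F_n(s))
\]
thus satisfy $L_{n+1}-L_n\to0$ uniformly on $[m_{n-k},m_{n+k}]$ for each $k\ge1$. For $n$ beyond some $n_0$ use $L_n$ on $[m_n,m_{n+1})$. Let $L$ be the running supremum of the resulting function, continued as a constant to the left of $m_{n_0}$. Then $L-L_n\to0$ uniformly on $[m_{n-k},m_{n+k}]$ for each $k$. The theorem follows from~\eqref{eq:poisson}, because the largest jump of $F_n$ tends to $0$.
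\end{proof}

\subsection{The light tailed case}

Assumptions~\ref{as:field} and~\ref{as:light} hold for the rest of the paper, with $\theta=1$ and $v=0$. Let $\mathcal{D}$ be the set of dyadic cubes of non-negative level. The following comparison is the main step.

\begin{prop}\label{prop:compare}
Let $A\in\mathcal{D}$, $\kappa\in\{-1,0,1\}$, $t\in\R$ and $\eps>0$. Then
\[
\frac1n\sum_{j<n}\sup_{s}\EE\Big[\Big(\PP[M_{n+\kappa}(A)\le s+t-5\eps\mid\F_j]-\PP[M_n(A)\le s\mid\F_j]^{e^{-t}}\Big)^+\Big]
\]
tends to $0$.
\end{prop}

\begin{proof}
Fix $\eta\in(0,1/2)$.\medskip

\emph{Step 1: parameters.} Choose $\ell$ so that $z$ is within $(R+1)2^{-j-\ell}$ of the boundary of its cube of level $j$ with frequency at most $\eta$. For a dyadic cube $Q$ of level $i$, let $Q^\circ$ consist of its points at distance more than $R2^{-i-\ell}$ from its boundary. Choose $r\ge1$ so that the frequency in Lemma~\ref{lem:typical}(c), with $\eta\eps$ in place of $\eps$, is at most $\eta$. By~\eqref{eq:D} and~\eqref{eq:osc} we may also require that
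\[
O_k=\{\osc_{B_{2^{-k-r-1}}}X_k\le\eps\}
\]
has $\hP$-probability at least $1-\eta^2/2$ for all $k$.

If a law $\mu$ on $\R$ is not concentrated on any $a+h\mathbb{Z}$, then $\|\mu^{*K}*f\|_{L^1}\to0$ for every $f\in L^1$ with integral zero~\cite{Stam,Foguel}. Partition $\R$ into intervals $I=[y,y+\eps)$ and average over the position of the partition. For large $K$ we find one for which
\[
\sum_I\big|\hP[S_K\in I]-\hP[S_{K+\kappa}\in I+t]\big|\le\eta^2/2,
\]
and for which $S_K$ is within $2\eta\eps$ of an endpoint with $\hP$-probability at most $12\eta$. Let $\mathcal{J}$ be the family of intervals with
\[
\hP[S_{K+\kappa}\in I+t,\ O_{K+\kappa}]\ge(1-\eta)\hP[S_K\in I].
\]
The other intervals contain $S_K$ with $\hP$-probability at most $\eta$. Removing the tilt gives
\begin{equation}\label{eq:untilt}
2^{d\kappa}\,\PP[S_{K+\kappa}\in I+t,\ O_{K+\kappa}]\ge(1-\eta)e^{-t-\eps}\,\PP[S_K\in I],\qquad I\in\mathcal{J}.
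\end{equation}

\emph{Step 2: two families of events.} Fix $s$ and $j$, with $j$ and $n-j$ larger than a constant. Let $\Gamma$ range over the dyadic cubes of level $j-\ell$ in $A$. A \emph{block} is a dyadic cube of level $j+K+r-1$ which lies in some $\Gamma^\circ$ and on which $X_j$ oscillates by at most $\eps$. For $\iota\in\{0,\kappa\}$ put $J=j+K+\iota$. An \emph{$\iota$-cell} is a dyadic cube of level $J+r$ contained in a block. Each block contains $2^{d\kappa}$ times as many $\kappa$-cells as $0$-cells.

For an $\iota$-cell $Q$, let $a_Q$ be the value of $X_j$ at the centre of its block, and let $h_Q$ be the value of $X_J-X_j$ at the centre of $Q$. Put
\[
\zeta_Q=\sup_{Q^\circ}(X_{n+\iota}-X_J),\qquad\zeta_Q'=\sup_{Q^\circ}(X_{n+\iota}-X_{J+r+\ell}).
\]
The pair $(\zeta_Q,\zeta_Q')$ is independent of $\F_J$, and its law depends on neither $Q$ nor $\iota$. Each $\Gamma$ contains at most $N=2^{d(K+r+\ell+1)}$ cells of either kind. Choose $q_k$ with
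\[
\PP[M_k(2^\ell U)>q_k]\le\eta/N\le\PP[M_k(2^\ell U)\ge q_k],
\]
and write $q=q_{n-j-K-r-\ell}$. For $I=[y,y+\eps)$ let
\[
H(Q,I)=\{\zeta_Q>s-a_Q-y-3\eps,\ \zeta_Q'>q\}.
\]
For $0$-cells and $\kappa$-cells respectively, define
\begin{align*}
E_Q&=\bigcup_{I\in\mathcal{J}}\{h_Q\in I\}\cap H(Q,I),\\
E_Q'&=\bigcup_{I\in\mathcal{J}}\{h_Q\in I+t,\ \osc_Q(X_J-X_j)\le\eps\}\cap H(Q,I).
\end{align*}
Each $E_Q'$ implies $M_{n+\kappa}(A)>s+t-5\eps$.

Conversely, $M_n(A)>s$ implies some $E_Q$, outside an event $\mathcal{B}_{n,j}$ which does not depend on $s$ and has frequency at most $20\eta$. Indeed, let $Q$ be the cube of level $j+K+r$ containing $z$. By Lemmas~\ref{lem:typical} and~\ref{lem:rare}, outside such an event all of the following hold:
\begin{itemize}
\item $Q$ is a $0$-cell and $x^*\in Q^\circ$;
\item $X_j$ and $X_{j+K}$ oscillate by at most $\eta\eps$ on $Q$;
\item $X_{j+K}(z)-X_j(z)$ lies in some $I\in\mathcal{J}$, more than $2\eta\eps$ from its endpoints;
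\item $\zeta_Q'>q$.
\end{itemize}
Then $h_Q\in I=[y,y+\eps)$ and $M_n(A)\le a_Q+y+3\eps+\zeta_Q$, as required.\medskip

\emph{Step 3: comparison.} Put $\lambda_\Gamma=\sum_{Q\subset\Gamma}\PP[E_Q\mid\F_j]$ and $\lambda=\sum_\Gamma\lambda_\Gamma$. Note that $\lambda_\Gamma\le\eta$. Applying~\eqref{eq:untilt} in each block gives
\[
\sum_{Q\subset\Gamma}\PP[E_Q'\mid\F_j]\ge(1-\eta)e^{-t-\eps}\lambda_\Gamma .
\]
For distinct $\kappa$-cells $Q_1,Q_2$, the variable $\zeta_{Q_2}'$ is independent of $\F_j$ and $E_{Q_1}'$ jointly. Hence $\PP[E_{Q_1}'\cap E_{Q_2}'\mid\F_j]\le(\eta/N)\PP[E_{Q_1}'\mid\F_j]$. By Bonferroni's inequality, some $E_Q'$ with $Q\subset\Gamma$ occurs with conditional probability at least $(1-\eta)^2e^{-t-\eps}\lambda_\Gamma$. Given $\F_j$, events belonging to different $\Gamma$ are independent. Therefore
\begin{gather*}
\PP[M_{n+\kappa}(A)\le s+t-5\eps\mid\F_j]\le\exp\{-(1-\eta)^2e^{-t-\eps}\lambda\},\\
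e^{-\lambda/(1-\eta)}\le\prod_\Gamma(1-\lambda_\Gamma)\le\PP[M_n(A)\le s\mid\F_j]+\PP[\mathcal{B}_{n,j}\mid\F_j].
\end{gather*}
So the first probability is at most
\[
\big(\PP[M_n(A)\le s\mid\F_j]+\PP[\mathcal{B}_{n,j}\mid\F_j]\big)^{(1-\eta)^3e^{-t-\eps}} .
\]
The quantity in the statement can only increase when $\eps$ decreases. We may thus let $n\to\infty$ and then $\eta,\eps\to0$. The claim follows from the uniform continuity of $(p,a)\mapsto p^a$ on $[0,2]$ times a compact subset of $(0,\infty)$.
\end{proof}

\begin{lem}\label{lem:tight}
For each $A\in\mathcal{D}$ the sequence $M_n(A)-m_n$ is tight.
\end{lem}

\begin{proof}
Take expectations in Proposition~\ref{prop:compare} with $t=0$ and $\kappa=-1$, and iterate. For fixed $k$, uniformly in $s$,
\[
\PP[M_n(A)\le s-1]\le\PP[M_{n+k}(A)\le s]+o(1).
\]
Given $N$, choose $k$ so that $A$ contains $N$ translates of $2^{-k}A$ at mutual distances more than $R2^{-k}$. Then
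\[
\PP[M_n(A)\le s-b-1]\le\PP[M_n(A)\le s]^N+\PP[\textstyle\inf_AX_k<-b]+o(1).
\]
Let $s+1$ be the least $(1-\delta)$-quantile of $M_n(A)$, and take $N$ and then $b$ large. This shows that $M_n(A)$ is tight around its own median. That median is $m_n+O(1)$, because $\PP[M_n(A)>s]\le\PP[M_n>s]\le|A|^{-1}\PP[M_n(A)>s]$.
\end{proof}

\begin{prop}\label{prop:limit}
Every subsequence has a further subsequence along which
\[
\PP[g\,e^{X_n-m_n}\le1]\to\EE[e^{-Z(g)}],\qquad\PP[g\,e^{X_{n+1}-m_n}\le1]\to\EE[e^{-Z(g)}]
\]
for all $g\in\mathcal{C}$. Here $Z$ is an invariant measure which charges every cube a.s., and $\EE[e^{-Z(U)}]=1/2$.
\end{prop}

\begin{proof}
By a diagonal argument there are $j_n\in[n/2,n)$ along which the summand in Proposition~\ref{prop:compare} tends to $0$ for all $A$, $\kappa$ and rational $t,\eps$, both for $n$ and for $n+1$. Pass to a subsequence along which the variables
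\[
\PP[M_{n+\iota}(A)\le m_n+s\mid\F_{j_n}],\qquad A\in\mathcal{D},\ s\in\mathbb{Q},\ \iota\in\{0,1\},
\]
converge jointly in law. Their limits satisfy
\[
G_\iota(A,s+t-5\eps)\le G_{\iota'}(A,s)^{e^{-t}}
\]
for all $\iota,\iota'$ and all rational $s,t$ and $\eps>0$. Hence $Z(A)=-e^s\log G_\iota(A,s)$ depends on neither $s$ nor $\iota$. By Lemma~\ref{lem:tight}, $0<Z(A)<\infty$ a.s.

By Lemma~\ref{lem:typical}(d), with probability tending to one the maximum over $A$ is attained at distance more than $R2^{-j_n}$ from $\partial A$. So the maxima over cubes $A_i\in\mathcal{D}$ with disjoint interiors are asymptotically independent given $\F_{j_n}$. It follows that $Z$ is additive under dyadic subdivision and that
\begin{equation}\label{eq:fdd}
\PP[M_{n+\iota}(A_i)\le m_n+s_i,\ i\le p]\to\EE\Big[\exp\Big\{-\sum_{i\le p}e^{-s_i}Z(A_i)\Big\}\Big].
\end{equation}

Place the mass $Z(A)$ at the centre of each cube $A$ of level $k$. As $k\to\infty$ these measures converge vaguely. By~\eqref{eq:fdd} the law of the limit is preserved by dyadic translations, and hence by all translations. By Fubini's theorem a stationary random measure a.s.\ does not charge a given Lebesgue null set. So the limit gives mass $Z(A)$ to each $A\in\mathcal{D}$, and we denote it by $Z$ as well. Approximating $g\in\mathcal{C}$ from above and below by dyadic step functions turns~\eqref{eq:fdd} into the stated convergence.

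The probability $\PP[g\,e^{X_n-m_n}\le1]$ factorises over functions whose supports are more than $R$ apart, so $Z$ has range of dependence $R$. Since $T_1g\in\mathcal{C}$ a.s., conditioning on $Y_0$ shows that $\PP[g\,e^{X_{n+1}-m_n}\le1]\to\EE[\Phi(T_1g)]$. Thus $Z$ is invariant. Finally, the limit law of $M_n-m_n$ is continuous, which gives $\EE[e^{-Z(U)}]=1/2$.
\end{proof}

\subsection{Identification of the limit}

It remains to show that $Z$ does not depend on the subsequence.

\begin{lem}\label{lem:slow}
Let $Z$ be invariant and put $\Psi(t)=\EE[\min\{Z(U),e^t\}]$. Then $\Psi(t+1)/\Psi(t)\to1$ as $t\to\infty$.
\end{lem}

\begin{proof}
The functional $\varphi=1-\Phi$ is monotone, concave, subadditive and translation invariant. Put $u(\lambda)=\varphi(\lambda\ind_U)$. Then $\varphi(\lambda g)\le C\max\{1,\sup g\}u(\lambda)$, with $C$ depending only on the support of $g$. Let $g_1,g_2\ge0$ be bounded, with disjoint compact supports. For a large fixed $k$, invariance and dominated convergence give, as $\lambda\to0$,
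\begin{equation}\label{eq:additive}
\varphi(\lambda g_1)+\varphi(\lambda g_2)-\varphi(\lambda g_1+\lambda g_2)=\EE[\varphi(\lambda T_kg_1)\varphi(\lambda T_kg_2)]=o(u(\lambda)).
\end{equation}

By concavity, every sequence $\lambda\to0$ has a subsequence along which $u(\lambda y)/u(\lambda)\to w(y)$ for all $y>0$, with $w$ concave and $w(1)=1$. A cube $Q$ of side $\rho$ satisfies $\varphi(\lambda\ind_Q)\ge\lceil1/\rho\rceil^{-d}u(\lambda)$. Pack $2U$ with small disjoint cubes and use~\eqref{eq:additive}. Since $Y$ is locally bounded and continuous almost everywhere, a.s.
\[
\liminf\frac{\varphi(\lambda y\,T_1\ind_U)}{u(\lambda)}\ge\int_{2U}w\big(ye^{Y_0(x/2)}\big)\,\ud x .
\]
Fatou's lemma gives $w(y)\ge2^d\,\EE[w(ye^{Y(0)})]$. So the non-increasing function $s\mapsto e^{-s}w(e^s)$ is superharmonic for $S$ under $\hP$. It is constant by~\eqref{eq:liminf} and Lemma~\ref{lem:super}. Thus $u(\lambda)/\lambda=\int_0^\infty e^{-\lambda y}\PP[Z(U)>y]\,\ud y$ is slowly varying at $0$. By Karamata's Tauberian theorem~\cite[Theorem 1.7.1]{BGT}, $x\mapsto\int_0^x\PP[Z(U)>y]\,\ud y$ is slowly varying at infinity, which is the claim.
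\end{proof}

By Kolmogorov's extension theorem, an invariant measure can be realised together with the fields in such a way that
\begin{equation}\label{eq:realise}
\EE[e^{-Z(g)}\mid\F_k]=\Phi(T_kg)\qquad\text{for all }k\text{ and }g .
\end{equation}

\begin{prop}\label{prop:unique}
Let $Z$ and $Z'$ be invariant measures, each realised as in~\eqref{eq:realise}, and conditionally independent given $\F_\infty$. Then $Z'$ is a.s.\ a deterministic multiple of $Z$.
\end{prop}

\begin{proof}
We have
\[
\EE\big[e^{-Z(g)-Z'(g')}\mid\F_\infty\big]=\lim_{k\to\infty}\Phi(T_kg)\Phi'(T_kg').
\]
Here $\Phi(T_kg)$ depends only on the restriction of $X_k$ to the support of $g$, and it factorises over functions with supports more than $R$ apart. So the pair $(Z,Z')$ is stationary and has range of dependence $R$. The formula also shows that, given $\F_k$, the pair is distributed as $e^{X_k(x)}$ times an independent copy of $(Z,Z')(2^k\ud x)$. In particular $\bar Z=Z+Z'$ is invariant.

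Let $\Psi$ be the function of Lemma~\ref{lem:slow} for $\bar Z$. That lemma implies, for bounded sets $B$, for $\delta>0$ and for $s,t\ge0$,
\begin{equation}\label{eq:potter}
e^t\,\PP[\bar Z(B)>e^t]=o(\Psi(t)),\qquad\Psi(t+s)\le C_\delta e^{\delta s}\Psi(t).
\end{equation}

\emph{Step 1: Palm measures.} For a functional $F\ge0$ of the pair put
\[
\Pi[F]=\EE\int_UF\big((Z,Z')(x+\cdot)\big)\,Z(\ud x),
\]
and define $\bar\Pi\ge\Pi$ in the same way with $\bar Z(\ud x)$. These measures may be infinite. We claim that, for integers $i\ge0$ and for fixed $\rho>0$ as $t\to\infty$,
\begin{equation}\label{eq:palm}
\bar\Pi\big[e^{-e^{-t}\bar Z(B_{2^{-i}})}\big]\le\Psi(t+id\log2),\qquad\bar\Pi\big[e^{-e^{-t}\bar Z(B_\rho)}\big]\sim\Psi(t).
\end{equation}
For the inequality, note that each cube $Q\subset U$ of level $i$ contributes at most $\min\{\bar Z(Q),e^t\}$ to the integral. For the matching lower bound put $B=U+B_\rho$. The second Palm expectation is at least
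\[
e^{-\delta}\,\EE[\bar Z(U);\bar Z(B)\le\delta e^t]\ge e^{-\delta}\big(\Psi(t+\log\delta)-\delta e^t\,\PP[\bar Z(B)>\delta e^t]\big),
\]
and the right side is asymptotic to $e^{-\delta}\Psi(t)$.

Put $\chi(t)=\Pi[e^{-e^{-t}\bar Z(B_1)}]$. Choose integers $t_m\to\infty$ along which $\chi/\Psi$ converges to some $c\in[0,1]$. Fix a cube $A$ and $a,a'>0$, and let $W=aZ+a'Z'$. We will prove that
\begin{equation}\label{eq:goal}
\EE\big[(Z(A)-c\bar Z(A))e^{-W(A)}\big]=0 .
\end{equation}
By uniqueness of Laplace transforms this gives $Z=c\bar Z$ a.s. Since neither measure is a.s.\ zero, $0<c<1$ and the proposition follows.\medskip

\emph{Step 2: martingales.} For $x$ in the interior of $A$ put $g_j=T_j\ind_{A-x}$. With $g_j$ held fixed, and $\Phi_W$ denoting the Laplace functional of $W$, define
\[
\Lambda_j=\Pi[e^{-W(g_j)}],\qquad\bar\Lambda_j=\bar\Pi[e^{-W(g_j)}],\qquad N_j=\Phi_W(g_j).
\]
By Campbell's formula, the left side of~\eqref{eq:goal} equals $\int_A(\Lambda_0-c\bar\Lambda_0)\,\ud x$. Campbell's formula and the star equation for the pair give
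\[
\Pi[e^{-W(g)}]=2^d\,\EE\big[e^{Y_0(0)}\Pi[e^{-W(T_1g)}]\big].
\]
So $\Lambda_j$ is a $\hP$-martingale, and likewise $\bar\Lambda_j$.

For $\delta>0$ let $\sigma=\min\{j:N_j<\delta\}$ and $e(\delta,x)=\hE[\bar\Lambda_\sigma;\sigma<\infty]$. The same computation on each event $\{\sigma=j\}$ gives
\[
\int_Ae(\delta,x)\,\ud x=\EE\Big[\bar Z(A)e^{-W(A)};\ \inf_j\EE[e^{-W(A)}\mid\F_j]<\delta\Big].
\]
This tends to $0$ with $\delta$, because a non-negative martingale with a positive limit has a positive infimum. Hence $\liminf_{\delta\to0}e(\delta,x)=0$ for almost every $x$. Fix such an $x$, and fix $\delta$. It suffices to show that $|\Lambda_0-c\bar\Lambda_0|\le e(\delta,x)$.

For an integer $t\ge0$ let $\tau=\tau_t=\min\{j:S_j\le-t\}$, which is $\hP$-a.s.\ finite. Put
\[
V_k=D(Y_k)+Y_k(0)^-,\qquad V_j^*=\max_{k<j}\big(V_k-(j-k)/2\big)^+,
\]
with $V_0^*=0$. By~\eqref{eq:D} and $\hE[e^{-S_1}]=2^d$, there is $\beta>0$ with $\hE[e^{2\beta V_0}]<\infty$. Then $\hE[e^{\beta V_j^*}]$ is bounded in $j$. By~\eqref{eq:osc}, $g_j\ge e^{S_j-C}$ on a centred ball of radius $2^{-V_j^*}/C$. Also $-S_j\le t+V_j^*+1$ for $j\le\tau$. So~\eqref{eq:potter} and~\eqref{eq:palm} give
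\begin{equation}\label{eq:upper}
\bar\Lambda_j\le C\Psi(t)e^{\beta V_j^*/2},\qquad j\le\tau .
\end{equation}
By the Cauchy--Schwarz inequality, $\hE[\bar\Lambda_j;\tau>j]\to0$ as $j\to\infty$. Optional stopping yields $\Lambda_0=\hE[\Lambda_\tau]$ and $\bar\Lambda_0=\hE[\bar\Lambda_\tau]$.\medskip

\emph{Step 3: the profile at time $\tau$.} Let $t\ge1$. Choose $\gamma\in(0,\beta]$ with $\hE[e^{-\gamma S_1}]\le e^{\beta/4}$, and put
\[
G(t)=\sum_{j\ge0}\hE\big[e^{-\gamma(S_j+t)};\ j<\tau,\ j<\sigma\big].
\]
On $\{\tau=j+i\}$ we have $1\le e^{-\gamma(S_j+t)}e^{-\gamma(S_{j+i}-S_j)}$. Summing over $j$, we get for $i\ge1$ and any functional $F\ge0$,
\begin{equation}\label{eq:lookback}
\hE[F(Y_{\tau-i});\ i\le\tau<\sigma]\le G(t)\,e^{\beta i/4}\,\hE[F(Y_0)e^{-\gamma S_1}].
\end{equation}
Apply this with $F(Y_k)=e^{\beta V_k}$, multiply by $e^{-\beta i/2}$ and sum over $i$. This gives
\begin{equation}\label{eq:Vstar}
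\hE[e^{\beta V_\tau^*};\ \tau<\sigma]\le CG(t).
\end{equation}
For $b\ge1$ let $\mathcal{R}_b$ be the event that $g_\tau\ge e^{-t-b}$ on $B_{1/b}$ and $g_\tau\le e^{-t+b}$ on $B_{R+3}$. For each $\eps>0$ there is $b$ such that
\begin{equation}\label{eq:irregular}
\hP[\mathcal{R}_b^c,\ \tau<\sigma]\le\eps G(t)\qquad\text{for all }t .
\end{equation}
Indeed, by~\eqref{eq:Vstar} we may restrict to $V_\tau^*\le b_1$ for a large $b_1$. The lower bound on $g_\tau$ then holds for large $b$. Moreover, for some $i_0=i_0(b_1)$ the generations $\tau-i$ with $i>i_0$ contribute at most $C$ to the oscillation of $X_\tau$ on $B_{(R+3)2^{-\tau}}$. For $i\le i_0$ use~\eqref{eq:lookback} with $F=\ind\{\omega(R+3)>b_2\}$ and $b_2$ large. As $S_\tau\le-t$, this proves~\eqref{eq:irregular}.

For fixed $b$ we claim that, uniformly on $\mathcal{R}_b$ as $t\to\infty$,
\begin{equation}\label{eq:factor}
\Lambda_\tau=N_\tau\chi(t)+o(\Psi(t)),\qquad\bar\Lambda_\tau=N_\tau\Psi(t)+o(\Psi(t)).
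\end{equation}
Split $g_\tau$ into its part $g'$ on $B_{R+3}$ and the rest $g''$. Both $e^{-W(g')}$ and $e^{-e^{-t}\bar Z(B_1)}$ lie between $\exp\{-Ce^{-t}\bar Z(B_{R+3})\}$ and $\exp\{-e^{-t}\bar Z(B_{1/b})/C\}$. By~\eqref{eq:palm} their distance in $L^1(\bar\Pi)$ is $o(\Psi(t))$. The finite range of dependence gives
\[
\Pi\big[e^{-e^{-t}\bar Z(B_1)}e^{-W(g'')}\big]=\chi(t)\Phi_W(g''),
\]
and similarly for $\bar\Pi$. Finally, $0\le\Phi_W(g'')-N_\tau\le1-\Phi_W(g')\to0$. This proves~\eqref{eq:factor}.\medskip

\emph{Step 4: the product $\Psi G$ is bounded.} Put $p(t)=\hP[\tau_t<\sigma]$. For a non-degenerate random walk, the expected number of visits to a unit interval before entering $(-\infty,-1]$ is bounded uniformly in the interval. This follows by splitting the path at its minimum and applying the duality lemma~\cite[Section XII.2]{Feller}. Split the sum defining $G(t)$ at the times $\tau_0,\dots,\tau_{t-1}$ and use the Markov property. We obtain $G(t)\le C\sum_{u<t}e^{-\gamma(t-u)}p(u)$. By~\eqref{eq:potter},
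\begin{equation}\label{eq:ladder}
\Psi(t)G(t)\le C_1\max_{u<t}\Psi(u)p(u).
\end{equation}
On $\mathcal{R}_b\cap\{\tau<\sigma\}$ we have $N_\tau\ge\delta$, so $\bar\Lambda_\tau\ge\delta\Psi(t)/2$ for large $t$. Markov's inequality and~\eqref{eq:irregular} with $\eps=1/(2C_1)$ give, for large $t$,
\[
\Psi(t)p(t)\le\frac{2\bar\Lambda_0}\delta+\frac12\max_{u<t}\Psi(u)p(u).
\]
Thus $\Psi p$ is bounded, and so is $\Psi G$ by~\eqref{eq:ladder}.\medskip

\emph{Step 5: conclusion.} Take any $\eps>0$, let $b$ be as in~\eqref{eq:irregular}, and put $t=t_m$. We split $\Lambda_0-c\bar\Lambda_0=\hE[\Lambda_\tau-c\bar\Lambda_\tau]$ into three parts, noting that $|\Lambda_\tau-c\bar\Lambda_\tau|\le\bar\Lambda_\tau$. The event $\{\sigma\le\tau\}$ contributes at most $e(\delta,x)$, by optional stopping. The event $\mathcal{R}_b^c\cap\{\tau<\sigma\}$ contributes at most $C\sqrt\eps\,\Psi(t)G(t)\le C\sqrt\eps$, by~\eqref{eq:upper}, \eqref{eq:Vstar}, \eqref{eq:irregular} and the Cauchy--Schwarz inequality. On the remaining event $\Lambda_\tau/\bar\Lambda_\tau\to c$ uniformly by~\eqref{eq:factor}, so it contributes $o(1)\bar\Lambda_0$. Letting $m\to\infty$ and then $\eps\to0$ gives $|\Lambda_0-c\bar\Lambda_0|\le e(\delta,x)$.
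\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
By Proposition~\ref{prop:unique}, an invariant measure is determined in law up to a constant factor. The condition $\EE[e^{-Z(U)}]=1/2$ fixes the factor. So the convergence in Proposition~\ref{prop:limit} holds along the whole sequence. In particular, $M_n-m_n$ and $M_{n+1}-m_n$ have the same limit law. Its distribution function is strictly increasing, hence $m_{n+1}-m_n\to0$.

Now apply Proposition~\ref{prop:unique} to two conditionally independent copies of $Z$. They have the same law, so they are equal a.s. Thus $Z$ is a measurable function of the fields. Finally, given $\F_k$, the event $\{g\,e^{X_n-m_n}\le1\}$ is the event that $T_kg\cdot e^{\tilde X_{n-k}-m_n}\le1$ for an independent cascade $\tilde X$. Since $T_kg\in\mathcal{C}$ a.s.\ and $m_n-m_{n-k}\to0$, its conditional probability converges a.s.\ to $\Phi(T_kg)$. By~\eqref{eq:realise} this equals $\EE[e^{-Z(g)}\mid\F_k]$. Undoing the normalisation $\theta=1$, $v=0$ completes the proof.
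\end{proof}

\end{document}
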